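\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\LQG}{\mathrm{LQG}}
\newcommand{\crit}{\mathrm{crit}}

\begin{document}

\title[Weyl scaling and the Liouville metric]{Weyl scaling and the Liouville metric:\\ rigidity and anisotropic counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dub\'edat and Falconet asked whether Weyl scaling characterizes the Liouville metric, as its analogue characterizes Gaussian multiplicative chaos. We consider continuous length metrics which are measurable functions of a planar log-correlated field and satisfy Weyl scaling with parameter $\xi$. Such a metric, covariant under translations and the symmetries of the square, exists if and only if $\xi\le\xi_\crit$, and it is then a constant multiple of the Liouville quantum gravity metric. No locality, scale covariance, tightness across scales or moment bound is assumed. Translation covariance alone does not suffice: for small $\xi$ we construct a continuum of stationary solutions, no two of which are proportional.
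\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gaussian multiplicative chaos, introduced by Kahane \cite{Kah}, gives a meaning to the measure $e^{\gamma\phi}dx$ when $\phi$ is a log-correlated Gaussian field. Shamov \cite{Sha} found a description of it which involves no approximation. Suppose that a random measure $M$ is a measurable function of $\phi$ and that
\begin{equation}\label{eq:shamov}
M(\phi+f)=e^{\gamma f}M(\phi)\quad\text{a.s.}
\end{equation}
for each Cameron--Martin direction $f$. Then $M$ is determined by its expectation, provided the latter is $\sigma$-finite. In particular, there is at most one stationary solution of \eqref{eq:shamov} with finite intensity, up to a constant. Its locality and its scaling relation are consequences of \eqref{eq:shamov}.

Dub\'edat and Falconet \cite{DF} studied the length element $e^{\xi\phi}ds$ for a $\star$-scale invariant field $\phi$. They proved tightness for small $\xi$ and showed that subsequential limits are consistent with Weyl scaling, the metric counterpart of \eqref{eq:shamov}. They then asked whether a measurable function $D$ of the field is uniquely determined by the rule
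\begin{equation}\label{eq:weyl}
D(\phi+f)=e^{\xi f}\cdot D(\phi)\quad\text{a.s.}
\end{equation}

The Liouville quantum gravity (LQG) metric has since been constructed. Tightness in the subcritical phase is due to Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF}, following \cite{DD,DF}. Uniqueness is due to Gwynne and Miller \cite{GM2}, building on \cite{DFGPS,GM1}. Ding and Gwynne \cite{DG3} extended it to all $\xi>0$. Besides Weyl scaling, these uniqueness theorems assume locality, translation covariance and a hypothesis relating different scales. The weakest form of this hypothesis that we know is the \emph{tightness across scales} of \cite{DG1}. It says that at every scale, easy and hard crossing lengths are of one deterministic order once the coarse field is factored out. For approximation schemes, this is what the tightness proofs establish, and they do so by an induction starting at the ultraviolet cutoff. An abstract solution of \eqref{eq:weyl} has no cutoff, so these results leave the question of \cite{DF} open.

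We answer it here. Some symmetry has to be imposed, because multiplying a solution by a deterministic conformal factor gives another one. For measures, stationarity is enough. For metrics, we find that it is not: when $\xi$ is small, there is a continuum of stationary solutions of \eqref{eq:weyl}. On the other hand, uniqueness holds in the full range of $\xi$ once we add the eight symmetries of the square. Every continuous length metric satisfying \eqref{eq:weyl} with these symmetries is a multiple of the LQG metric. In particular, it satisfies an exact scaling relation with the exponent $Q(\xi)$ of Liouville first passage percolation, although neither dilations nor $Q$ appear in the assumptions.

The main task is to derive tightness across scales from qualitative hypotheses, after which we apply \cite{DG1,DG3}. Continuity of the metric at the thickest points of the field replaces the base of the induction. Concentration comes from Gaussian isoperimetry, together with the fact that the set where an $H^1$ function is large can be bypassed cheaply.

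Sections 2 and 3 contain the definitions and the main theorems. Section 4 turns \eqref{eq:weyl} into a pathwise and local identity. Section 5 proves Russo--Seymour--Welsh (RSW) estimates, and Section 6 proves concentration at suitably chosen scales. The uniqueness theorem is completed in Section 7, and the counterexamples are built in Section 8. The estimates on the field alone are collected in the appendix.

\section{Definitions}

\subsection{The field}
We use the field of \cite{DF}. Let $k$ be smooth, radial, nonnegative and supported in $B(0,1/10)$, with $\int k^2=1$. Let $W$ be a white noise on $\R^2\times(0,\infty)$. For $j\in\Z$, set
$$
\psi_j(x):=\int_{\R^2}\int_{2^{-j-1}}^{2^{-j}}k\Big(\frac{x-y}t\Big)t^{-3/2}\,W(dy,dt),\qquad
\phi_{m,n}:=\sum_{m\le j<n}\psi_j,\qquad \phi:=\phi_{0,\infty}.
$$
Unlike in \cite{DF}, the upper index is excluded from the sum. The $\psi_j$ are smooth and independent, with variance $\log2$, and $\psi_j$ has the law of $\psi_0(2^j\cdot)$. The spectral density of $\phi$ is
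\begin{equation}\label{eq:spec}
\hat C(\omega)=\int_0^1t\,\hat k(t\omega)^2dt\asymp(1+|\omega|^2)^{-1}.
\end{equation}
Hence its Cameron--Martin space is $H^1(\R^2)$, with an equivalent norm.

The field $\phi+\sum_{j<0}(\psi_j-\psi_j(0))$ has covariance exactly $-\log|x-y|$ on test functions of zero mean. Modulo an additive constant, it is therefore a whole-plane Gaussian free field (GFF). So $\phi$ is a GFF plus a continuous function, and any GFF plus a continuous function can be coupled with $\phi$ so that their difference is continuous.

\subsection{Weyl metrics}
Let $\mathcal M\subset C(\R^2\times\R^2)$ be the set of length metrics on $\R^2$ which induce the Euclidean topology. For $d\in\mathcal M$ and $f$ continuous, $e^f\cdot d\in\mathcal M$ is the length metric for which the length of a path $\pi$ is $\int_\pi e^f\,d\len(\cdot\,;d)$.

\begin{Def}
A \emph{Weyl metric} with parameter $\xi>0$ is a Borel map $D:\mathcal D'(\R^2)\to C(\R^2\times\R^2)$ such that $D(\phi)\in\mathcal M$ a.s.\ and \eqref{eq:weyl} holds for each fixed $f\in C_c^\infty(\R^2)$.

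It is \emph{covariant} under an isometry $\sigma$ if a.s.\ $D(\phi\circ\sigma)=D(\phi)(\sigma\cdot,\sigma\cdot)$. It is \emph{stationary} if it is covariant under each translation. It is \emph{square-symmetric} if it is stationary and covariant under the eight symmetries of $[-1,1]^2$.
\end{Def}

\subsection{The LQG metric}\label{sec:lqg}
Let $h\mapsto D(h)$ be a measurable map from distributions to lower semicontinuous metrics, possibly taking infinite values. It is a \emph{weak LQG metric} if the following hold whenever $h$ is a GFF plus a continuous function.
\begin{enumerate}
\item[I.] A.s., $D(h)$ is a length metric.
\item[II.] For each open $U$, the internal metric on $U$ is a.s.\ a measurable function of $h|_U$.
\item[III.] A.s., $D(h+f)=e^{\xi f}\cdot D(h)$ for all continuous $f$.
\item[IV.] For each $z$, a.s.\ $D(h(\cdot+z))=D(h)(\cdot+z,\cdot+z)$.
\item[V.] (Tightness across scales.) There are constants $\mathfrak c_r$ with the following property. Let $h$ be a GFF with circle averages $h_r$, and let $A$ be a round annulus. Then the distances across and around $rA$, divided by $\mathfrak c_re^{\xi h_r(0)}$, are tight in $(0,\infty)$ for $r>0$.
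\end{enumerate}

We use the following known results, for which we refer to \cite{GM2,Pfe}, \cite[Theorem 1.9]{DG1}, \cite{DG2} and \cite[Sections 1.3--1.4]{DG3}.

\begin{Th}\label{th:known}
For each $\xi>0$ there is a weak LQG metric $D^\LQG$, and any other one is a deterministic multiple of it. Its paths of finite length are continuous for the Euclidean topology. There is $Q=Q(\xi)>0$ such that for each $r>0$, a.s.
\begin{equation}\label{eq:coord}
D^\LQG(h)(r\cdot,r\cdot)=r^{\xi Q}D^\LQG(h(r\cdot)).
\end{equation}
There is $\xi_\crit\approx0.41$ such that $Q\ge2$ if and only if $\xi\le\xi_\crit$. In that case $D^\LQG(h)\in\mathcal M$ a.s.
\end{Th}

By uniqueness, $D^\LQG$ is covariant under the symmetries of the square: conjugating it by one of them multiplies it by a positive constant, a power of which is $1$.

\subsection{Crossing lengths and quantiles}
For a length metric $d$, $z\in\R^2$ and $i\in\Z$, define:
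\begin{itemize}
\item $X(d;z,i)$, the distance between $\partial B(z,2^{-i})$ and $\partial B(z,2\cdot2^{-i})$;
\item $Y(d;z,i)$, the infimal length of a \emph{circuit}, that is, a closed path with nonzero winding number about $z$, in the annulus $\{2\cdot2^{-i}<|x-z|<4\cdot2^{-i}\}$.
\end{itemize}
Both lie in $(0,\infty)$ when $d\in\mathcal M$, and a.s.\ when $d=D^\LQG(h)$. Given a Weyl metric $D$, set
$$
D_n:=e^{-\xi\phi_{0,n}}\cdot D(\phi)\quad(n\ge0),\qquad D_n:=e^{\xi\phi_{n,0}}\cdot D(\phi)\quad(n<0),
$$
and write $X_n:=X(D_n;0,n)$, $Y_n:=Y(D_n;0,n)$. Let $p_0$ be a small absolute constant, subject to \eqref{eq:au} and Lemma \ref{lem:good} below. For $p\in(0,p_0]$, define
\begin{gather*}
a_n:=\sup\{t:\Pro(\log X_n<t)\le p_0\},\qquad
u_n=u_n(p):=\inf\{t:\Pro(\log Y_n>t)\le p\},\\
w_n:=u_n+2\xi n\log2.
\end{gather*}

We will use two elementary geometric facts.

\smallskip
\noindent\textbf{(G1)} A path of diameter at least $\frac32 2^{-i}$ joins $\partial B(z,2^{-i})$ to $\partial B(z,2\cdot2^{-i})$ for some $z\in2^{-i-3}\Z^2$. Indeed, if $x,y$ realize the diameter, take $z$ nearest to $x-\frac34 2^{-i}(y-x)/|y-x|$.

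In particular, $Y_n$ is at least the minimum of a bounded number of translates of $X_n$. So for stationary $D$ and $p_0$ small enough,
\begin{equation}\label{eq:au}
a_n\le u_n.
\end{equation}

\noindent\textbf{(G2)} Given finitely many closed paths, call a connected component of their union a \emph{cluster}. Its \emph{hull} is the complement of the unbounded component of its complement. Hulls of distinct clusters are disjoint or nested. Hence the maximal hulls are disjoint compact sets, and they cover every point about which one of the paths winds. A hull has the same diameter as its cluster, and its boundary lies in the cluster. A cluster can be traversed by a closed path whose length is the sum of the lengths of its constituents.

\subsection{Notation}
Constants $c,C$ may change from line to line. They may depend on $k$, $\xi$ and other fixed parameters, but not on scale indices. A dyadic square of \emph{level} $j$ has side $2^{-j}$, and $\mathcal Z_j$ is the set of centers of those which meet $B(0,10)$. Finally,
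$$
S_i(z):=\phi_{0,i}(z)-2i\log2,\qquad O_i(z):=\text{oscillation of }\phi_{0,i}\text{ on }\bar B(z,4\cdot2^{-i}).
$$

\section{Statement of main results}

The first result is the metric analogue of Shamov's theorem.

\begin{Th}\label{th:main}
A square-symmetric Weyl metric with parameter $\xi$ exists if and only if $\xi\le\xi_\crit$. If $D$ is one, there is a deterministic $c>0$ such that $D(\phi)=c\,D^\LQG(\phi)$ a.s.
\end{Th}

In particular, such a metric solves the metric version of the cascade equation of \cite{ARV}, as envisaged in \cite{DF}. Namely, $D(\phi)=e^{\xi\phi_{0,n}}\cdot D_n$, where $D_n$ is independent of $\phi_{0,n}$ and $D_n(2^{-n}\cdot,2^{-n}\cdot)$ has the law of $2^{-\xi Qn}D(\phi)$. Since $\phi$ and the GFF differ by a continuous function, we also obtain the following.

\begin{Cor}
For maps with values in $\mathcal M$, axioms II and V can be removed from the characterization of the LQG metric, provided that axiom IV is also assumed for the symmetries of the square.
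\end{Cor}

The second result shows that the rotation by $\pi/2$ cannot be dropped.

\begin{Th}\label{th:counter}
There is $\xi_0>0$ such that for every $\xi\in(0,\xi_0)$ there is a family $(D^\rho)_{\rho>1}$ of stationary Weyl metrics, covariant under the reflections in both coordinate axes, no two of which are proportional and none of which is proportional to $D^\LQG$. They have versions satisfying axioms I--IV.
\end{Th}

Thus axiom V does not follow from the other four. We do not know the largest range of $\xi$ for Theorem \ref{th:counter}, and we do not classify the discontinuous solutions of \eqref{eq:weyl}.

The proof of Theorem \ref{th:main} has three stages.
\begin{enumerate}
\item The field $\phi_{0,n}$ nearly reaches the height $2n\log2$. Continuity of $D$ therefore forces easy crossings of $D_n$ to be short. An RSW argument transfers this to circuits and gives $w_n\le C\log n$.
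\item Consequently there are \emph{record scales}, after which $w$ grows at most very slowly. At such a scale, every small square is surrounded by a very short circuit. We use these circuits to show that $X_n$ cannot be much smaller than $e^{u_n}$.
\item A comparison with $D^\LQG$ shows that record scales occur with bounded gaps, which gives axiom V.
\end{enumerate}

Several ingredients are adapted from earlier work. The RSW argument is a version for lengths of the quasi-crossing cascade of K\"ohler-Schindler and Tassion \cite{KT}. The comparison through good annuli follows \cite{GM1,DG1}, and its iteration follows \cite{DG1}. Lemma \ref{lem:tube} is a crude form of the consistent displacement estimates for branching random walks \cite{FZ}. In Section 8, variances are bounded through the length that a geodesic spends in small boxes, as in \cite{DD,DF}, and geodesics are cut into pieces in the spirit of \cite{Bur}.

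\section{Weyl scaling and locality}

In \eqref{eq:weyl}, the exceptional set depends on $f$. We first remove this dependence, and obtain locality at the same time.

\begin{Lemma}\label{lem:pathwise}
Let $D$ be a Weyl metric. There is a Borel set $\Omega_0\subset\mathcal D'$ with $\Pro(\phi\in\Omega_0)=1$ and $D(\Omega_0)\subset\mathcal M$, with the following property. If $g_1,g_2\in\Omega_0$ and $g_1-g_2$ coincides with a continuous function $f$ on an open set $U$, then for every path $\pi$ in $U$,
\begin{equation}\label{eq:pathwise}
\len(\pi;D(g_1))=\int_\pi e^{\xi f}\,d\len(\cdot\,;D(g_2)).
\end{equation}
\end{Lemma}

\begin{proof}
We identify a distribution with its pairings against a countable dense family of test functions. We use the following consequence of Lusin's theorem.
\begin{itemize}
\item[$(*)$] If $V_i\to V$ in probability in a Polish space and the laws converge in total variation, then $F(V_i)\to F(V)$ in probability for every Borel map $F$ into a Polish space.
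\end{itemize}

\textbf{Step 1.} We construct a smoothing operation which preserves the law of $\phi$. Write $\|\theta\|_*^2:=\Var\langle\phi,\theta\rangle$. Let $\varrho_m$ be a nonnegative mollifier supported in $B(0,1/m)$. Convolution with $\varrho_m$ is a contraction for $\|\cdot\|_*$.

By \eqref{eq:spec} and the boundedness of $\nabla\log\hat C$, multiplication by $e^{i\omega\cdot x}$ has norm at most $\min(e^{C|\omega|},C(1+|\omega|))$. The function $\chi:=k*k$ is an average of such characters, since $\hat\chi\ge0$ and $\chi(0)=1$. By dominated convergence, we can choose $R_m\ge m$ so that multiplication by $\chi(\cdot/R_m)$ has squared norm at most $(1-1/m)^{-1}$. Set
$$
T_mg:=(1-1/m)\,\chi(\cdot/R_m)\,(\varrho_m*g)\in C_c^\infty.
$$
Then $\|\theta\|_*^2-\Var\langle T_m\phi,\theta\rangle\ge\|\theta\|_*^2/m$. Let $Z_m$ be a centered Gaussian distribution, independent of $\phi$, whose variance is the left-hand side. Then $T_m\phi+Z_m$ has the law of $\phi$, and $H^1$ embeds continuously in the Cameron--Martin space of $Z_m$.

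Since $\langle T_m\phi,\theta\rangle\to\langle\phi,\theta\rangle$ in $L^2$, we have $\langle Z_m,\theta\rangle\to0$ in $L^2$. By $(*)$, $D(T_m\phi+Z_m)\to D(\phi)$ in probability.

\textbf{Step 2.} Pass to a subsequence of $m$. Let $\mathcal C\subset C_c^\infty$ be countable and dense for $\|\cdot\|_{H^1}+\|\cdot\|_\infty$. By Fubini's theorem there is a Borel set $\Omega_0$ of full measure such that each $g\in\Omega_0$ has the following properties. First, $D(g)\in\mathcal M$ and $D(T_mg+Z_m)\to D(g)$ in probability. Second, for all $m$ and $f\in\mathcal C$, a.s.\ $D(T_mg+Z_m)\in\mathcal M$ and
\begin{equation}\label{eq:Zweyl}
D(T_mg+Z_m+f)=e^{\xi f}\cdot D(T_mg+Z_m).
\end{equation}
The law of $Z_m+f$ is continuous in total variation with respect to $f\in H^1$. So by $(*)$, for every $g\in\Omega_0$ and \emph{every} $f\in C_c^\infty$, \eqref{eq:Zweyl} holds a.s.

\textbf{Step 3.} Let $g_1,g_2,U,f$ be as in the statement. Then $f_m:=T_m(g_1-g_2)$ lies in $C_c^\infty$ and converges to $f$ locally uniformly in $U$. Apply \eqref{eq:Zweyl} to $g_2$ and $f_m$, and choose a suitable value of $Z_m$ for each $m$. We obtain $d_m\in\mathcal M$ such that, locally uniformly,
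$$
d_m\to D(g_2),\qquad e^{\xi f_m}\cdot d_m\to D(g_1).
$$
Fix $x\in U$ and $\delta>0$. Let $B\subset U$ be a closed disc centered at $x$ on which $|f-f(x)|<\delta$. If $y,y'$ are close to $x$, then for both limit metrics $y$ is strictly closer to $y'$ than to $\partial B$. For large $m$, nearly minimizing paths from $y$ to $y'$ therefore stay in $B$, for both approximating metrics. It follows that
$$
e^{\xi(f(x)-\delta)}D(g_2)(y,y')\le D(g_1)(y,y')\le e^{\xi(f(x)+\delta)}D(g_2)(y,y').
$$
This gives \eqref{eq:pathwise}.
\end{proof}

By the lemma, $D(g+f):=e^{\xi f}\cdot D(g)$ is well defined on $\Omega:=\Omega_0+C(\R^2)$, and \eqref{eq:pathwise} holds on $\Omega$. This map has an analytic graph, so it extends to a Borel map by Lusin's separation theorem. For the same reason, lengths in $U$ are a measurable function of $g|_U$. We use this version from now on. It satisfies axioms I--III, and also IV when $D$ is stationary.

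We have $D_n=D(\phi_{n,\infty})$. The map $g\mapsto D(g(2^n\cdot))(2^{-n}\cdot,2^{-n}\cdot)$ is again a Weyl metric, with the same symmetries. We call it $D$ \emph{rescaled at $n$}. Its quantiles are $(a_{n+i},u_{n+i})_{i\in\Z}$.

For square-symmetric $D$, the following hold.
\begin{enumerate}
\item[(P1)] $D_n=e^{\xi\phi_{n,i}}\cdot D_i$ for $n\le i$.
\item[(P2)] The $D_i$-lengths in an open set $U$ depend only on the restriction of $W$ to $\{t\le2^{-i},\ \operatorname{dist}(y,U)\le2^{-i}/10\}$.
\item[(P3)] The law of $D_i$ is invariant under translations and the symmetries of the square.
\item[(P4)] Events which are decreasing in $D_i$ are positively correlated.
\end{enumerate}
To see (P4), condition on the values $W(b)$ for finitely many disjoint boxes $b$ in $\R^2\times(0,2^{-i}]$. The field is $\sum_bW(b)f_b$ plus an independent remainder, where the $f_b$ are smooth and nonnegative because $k\ge0$. Conditional probabilities of decreasing events are thus decreasing in the $W(b)$. Harris' inequality and martingale convergence give (P4).

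Properties (P1)--(P3) also hold for $D_i^\LQG:=D^\LQG(\phi_{i,\infty})$, for every $\xi>0$. In Sections 5--7, $D$ is a square-symmetric Weyl metric.

\section{Russo--Seymour--Welsh estimates}

\subsection{Easy crossings}
The next lemma is where continuity becomes quantitative.

\begin{Lemma}\label{lem:easy}
For every $b>0$ there is $A$ such that $\Pro(X_n\ge n^A4^{-\xi n})\le n^{-b}$ for all large $n$.
\end{Lemma}

\begin{proof}
Let $A:=5\xi b+4\xi+1$. Suppose that the bound fails for infinitely many $n$, and consider these $n$. Let $m:=\lceil b\log_2n\rceil$. Choose $4^{m-1}$ dyadic squares of level $m$ in $[0,1]^2$, at mutual distance at least $2^{-m}$.

By Lemma \ref{lem:thick} and scaling, each square contains, with probability at least $1/2$, a point $z$ such that
$$
\phi_{m,n}\ge2(n-m)\log2-4\log n\quad\text{on }\bar B(z,4\cdot2^{-n}).
$$
Choose $z$ as a function of $\phi_{m,n}$ near the square. Since $D_n$ is independent of $\phi_{m,n}$, we have in addition $X(D_n;z,n)\ge n^A4^{-\xi n}$ with conditional probability at least $n^{-b}$.

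By (P2) these trials are independent, and $4^mn^{-b}\to\infty$. So with probability tending to one, some trial succeeds. By \eqref{eq:max} applied to $-\phi_{0,m}$, we also have $\phi_{0,m}\ge-3m\log2$ on $[-1,2]^2$ with probability tending to one. On these events,
$$
X(D_0;z,n)\ge n^{A-4\xi}2^{-5\xi m}\ge1.
$$
But $\sup_{z\in[0,1]^2}X(D_0;z,n)\to0$ a.s., because $D_0$ is uniformly continuous on compact sets. This is a contradiction.
\end{proof}

\subsection{From easy crossings to circuits}
Continuity alone gives no bound on the length of a circuit confined to an annulus. This is where we use the reflections.

\begin{Prop}\label{prop:rsw}
There is an absolute constant $N$ with the following property. If $\lambda_i>0$ and $\Pro(X(D_n;0,i)\ge\lambda_i)\le q_i$ for all $i\ge n$, then
$$
\Pro\Big(Y_n>N\sum_{i\ge n}\lambda_i\Big)\le N\sum_{i\ge n}q_i^{1/N}.
$$
\end{Prop}

\begin{proof}
Lengths are measured with $D_n$. Rectangles are closed and parallel to the axes. A \emph{crossing} of a rectangle is a path in it which joins its two short sides. A \emph{$\delta$-box} is a rectangle with sides $14\delta$ and $10\delta$.

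Crossings can be glued as follows. If $|v-v'|_\infty\le1$, a crossing of $v+[-6,6]\times[-5,5]$ meets every crossing of $v'+[-5,5]\times[-6,6]$. So if both rectangles are crossed at each vertex of a path in $\Z^2$, we obtain a path which follows it within bounded distance.

\textbf{Step 1.} We establish an alternative at each scale. Fix $i\ge n$ and use $\delta_i:=2^{-i-8}$ as the Euclidean unit. On $\{X(D_n;0,i)<\lambda_i\}$, there is a path in $\bar B(0,512)$ of length less than $\lambda_i$ and diameter at least $256$. Take a minimal subpath whose bounding rectangle has larger side $128$. Up to a rotation, it goes from the bottom to the top of a square of side $128$.

After trimming, we get a path $\pi$ from the bottom to the top of $[a,a+129]\times[s,s+127]$, inside this rectangle, with $a,s\in\Z$. Let $\pi'$ be its initial part, up to its first visit to height $s+10$. According to whether the width of $\pi'$ is at least $13$ or not, there is $b\in\Z\cap[a,a+129]$ such that one of the following holds:
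\begin{enumerate}
\item[(I)] $\pi'$ contains a crossing of $[b,b+12]\times[s,s+10]$;
\item[(II)] $\pi'$ is contained in $R':=[b,b+14]\times[s,s+10]$.
\end{enumerate}
For each choice of the rotation, of $(a,s,b)$ and of the type, consider the decreasing event that such a path of length less than $\lambda_i$ exists. There are at most $N_1$ of these events, with $N_1$ absolute. By (P4) and the square-root trick, one of them fails with probability at most $\eps_i:=q_i^{1/N_1}$. Fix one, and say that $i$ has its type.

Suppose that $i$ has type I. By (P3) and gluing, any given $16\delta_i$-box has a crossing of length at most $N_2\lambda_i$, except with probability $N_2\eps_i$. Here $N_2\ge3$ is absolute.

Suppose that $i$ has type II. Intersect the event with its mirror image in the line of height $s+5$. Except with probability $2\eps_i$, we get two paths of length less than $\lambda_i$. Each contains a subpath which joins the long sides of $R'$ inside $R'$. One reaches height $s+127$ and the other reaches height $s-117$. Any crossing of $R'$ meets both. Its union with them therefore contains a crossing of
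$$
R:=[a-1,a+159]\times[s-107,s+117].
$$
This is a $16\delta_i$-box, and it contains the $\delta_i$-box $R'$ in its interior. By (P3), this construction can be moved to any given $16\delta_i$-box.

\textbf{Step 2.} We iterate. Let $R_0$ be a $\delta_n$-box, and consider in turn $i=n+4,n+8,\dots$. As long as the type is II, Step 1 gives deterministic nested boxes $R_0\supset R_1\supset\cdots$, with two paths at each stage. All the events involved hold, except with probability $N_2\sum_i\eps_i$.

If type I is met, the current box is crossed. Going back up, $R_0$ has a crossing of length at most $N_2\sum_i\lambda_i$.

Otherwise the boxes shrink to an interior point of $R_0$. Let $\eta_l$ be a straight crossing of $R_l$. Its union with the paths of the first $l$ stages contains a simple crossing of $R_0$. If this crossing meets $\eta_l$, replace the part between its first and last visits to $\eta_l$ by a nearly minimizing path. Since $D_n\in\mathcal M$, for large $l$ this path is arbitrarily short and stays in $R_0$. The rest has length at most $2\sum_i\lambda_i$, so the same bound holds.

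Finally, gluing the crossings of a bounded number of $\delta_n$-boxes gives a circuit in the annulus which defines $Y_n$.
\end{proof}

\begin{Cor}\label{cor:w}
For each $p$, we have $w_n\le C\log n$ for all large $n$.
\end{Cor}

\begin{proof}
By \eqref{eq:tilt} with $\beta=1$ and scaling,
$$
\Pro\Big(\sup_{\bar B(0,2\cdot2^{-i})}\phi_{n,i}\ge(i-n)\log2+\log n\Big)\le Cn^{-1}2^{-(i-n)/2}.
$$
Use (P1) and Lemma \ref{lem:easy} with $b=2N$. Then Proposition \ref{prop:rsw} applies with
$$
\lambda_i=n^\xi2^{\xi(i-n)}i^A4^{-\xi i},\qquad q_i=i^{-2N}+Cn^{-1}2^{-(i-n)/2}.
$$
We have $\sum_{i\ge n}\lambda_i\le Cn^{A+\xi}4^{-\xi n}$, and $\sum_{i\ge n}q_i^{1/N}\to0$ as $n\to\infty$.
\end{proof}

\section{Concentration at record scales}

Fix $p\in(0,p_0]$ and $M\ge0$. We say that $n\in\Z$ is an \emph{$M$-record} if
$$
w_{n+i}\le w_n+M+i^{1/5}\quad\text{for all }i\ge0.
$$

\begin{Prop}\label{prop:conc}
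For every $q>0$ there is $\Lambda=\Lambda(p,M,q)$ such that at every $M$-record $n$,
$$
\Pro(\log X_n<u_n-\Lambda)\le q.
$$
\end{Prop}

After rescaling $D$ at $n$ and multiplying it by a constant, we may assume that $n=0$ and $u_0=0$. No constant in this section depends on $D$. We need three lemmas.

\begin{Lemma}\label{lem:circuits}
Let $G_j$ be the event that for every $z\in\mathcal Z_j$ there is $i\in[j/2,j]$ with $Y(D_0;z,i)<e^{M-j^{1/5}}$. Then $\Pro(G_j^c)\le Ce^{-cj^{1/5}}$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{lem:good} to $E_i(z):=\{\log Y(D_i;z,i)\le u_i\}$, and Lemma \ref{lem:tube} with $b=3/\xi$. Outside an event of the stated probability, each $z\in\mathcal Z_j$ has an index $i\in[j/2,j]$ such that $E_i(z)$ holds, $O_i(z)\le C_0$ and $\xi S_i(z)<-3j^{1/5}$. By (P1) and the record property,
$$
\log Y(D_0;z,i)\le w_i+\xi S_i(z)+\xi C_0\le M-2j^{1/5}+\xi C_0.
$$
This is less than $M-j^{1/5}$ for large $j$.
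\end{proof}

\begin{Lemma}\label{lem:shift}
For each $q>0$ there is $R(q)$ with the following property. If $\phi$ belongs to each of $\mathcal A,\mathcal B\subset\mathcal D'$ with probability at least $q$, then there are $g\in\mathcal A$ and $f\in C_c^\infty$ such that $g+f\in\mathcal B$ and $\|f\|_{H^1}\le R(q)$.
\end{Lemma}

\begin{proof}
Take an orthonormal basis $(e_l)\subset C_c^\infty$ of the Cameron--Martin space. Write $\phi=\sum_{l\le m}\mathsf N_le_l+\phi^{(m)}$, where the $\mathsf N_l$ are independent standard Gaussians and $\phi^{(m)}$ is independent of them. Let
$$
\mathcal A_m:=\Big\{x\in\R^m:\Pro\Big(\sum_{l\le m}x_le_l+\phi^{(m)}\in\mathcal A\Big)>\tfrac12\Big\},
$$
and define $\mathcal B_m$ in the same way. By martingale convergence, both sets have Gaussian measure at least $q/2$ for large $m$. By Gaussian concentration, there are $x\in\mathcal A_m$ and $y\in\mathcal B_m$ with $|x-y|$ bounded in terms of $q$ only. Two events of probability greater than $1/2$ intersect, so one value of $\phi^{(m)}$ works for both $x$ and $y$. Take $f=\sum_l(y_l-x_l)e_l$.
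\end{proof}

\begin{Lemma}\label{lem:cover}
Let $f\in C_c^\infty$ with $\|f\|_{H^1}\le R$, and let $J\ge1$. There is a finite family of dyadic squares of levels $j\ge J$, with at most $R^2j^4$ squares of level $j$, outside of which $f\le2^JR+C$.
\end{Lemma}

\begin{proof}
Take the squares $P$ of level $j\ge J$ such that $\|\nabla f\|_{L^2(P)}>j^{-2}$. There are at most $R^2j^4$ of level $j$, and none for large $j$ because $f$ is smooth. Let $x$ lie outside them, and let $P_J\supset P_{J+1}\supset\cdots$ be dyadic squares containing $x$. The average of $f$ on $P_J$ is at most $2^JR$. The Poincar\'e inequality is scale invariant in the plane, so the averages on $P_j$ and $P_{j+1}$ differ by at most $Cj^{-2}$. Summing over $j$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Suppose that $\Pro(X_0<e^{-\Lambda})>q$. For $\Lambda$ large, we will build a circuit which is too short to be compatible with $u_0=0$.

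\textbf{Step 1.} We fix the constants. There is an absolute $N_3$ with the following property. If $1/20\le|v|\le1/5$, the square lattice $\Z v+\Z v^\perp$ contains a loop with at most $N_3$ edges, winding once about $0$, whose vertices are within $2/5$ of $\partial B(0,3)$.

Set $\eps:=p/(4N_3)$. Choose $j_1\ge100$ such that $\Pro(G_{j_1}^c)\le p/2$ and $e^{M-j_1^{1/5}}\le\eps$, and set $\eta:=2^{-j_1}$. Let $L_r(x,y)$ be the infimal $D_0$-length of a path in $B(x,r)$ from $\bar B(x,\eta)$ to $\bar B(y,\eta)$.

Stop a path from $\partial B(0,1)$ to $\partial B(0,2)$ when it is first at distance $1/10$ from its starting point. By a union bound, there are deterministic $x,y\in\mathcal Z_{j_1}$ with $1/20\le|x-y|\le1/5$ and
$$
\Pro\big(L_{1/5}(x,y)<e^{-\Lambda}\big)\ge q':=q/|\mathcal Z_{j_1}|^2.
$$
Let $R:=R(\min(q',\eps/2))$. Choose $J$ so that
\begin{equation}\label{eq:J}
\sum_{j\ge J}\Pro(G_j^c)\le\frac\eps2,\qquad
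\sum_{j\ge J}R^2j^4e^{M-j^{1/5}}\le\frac\eps2,\qquad
\sum_{j\ge J}8R^2j^42^{-j/2}<\eta.
\end{equation}
None of $\eps,\eta,R,J$ depends on $\Lambda$. We may therefore take $\Lambda$ such that $e^{\xi(2^JR+C)-\Lambda}<\eps/2$, with $C$ as in Lemma \ref{lem:cover}.

\textbf{Step 2.} We claim that
\begin{equation}\label{eq:likely}
\Pro\big(L_{1/4}(x,y)\ge\eps\big)\le\eps.
\end{equation}
If not, Lemma \ref{lem:shift} applies to the subsets of $\Omega$ given by
$$
\mathcal A=\{L_{1/5}(x,y)<e^{-\Lambda}\},\qquad \mathcal B=\{L_{1/4}(x,y)\ge\eps\}\cap\bigcap_{j\ge J}G_j.
$$
It gives $g\in\mathcal A$ and $f$ with $g+f\in\mathcal B$ and $\|f\|_{H^1}\le R$. Let $\pi\subset B(x,1/5)$ join the two small discs, with $D(g)$-length less than $e^{-\Lambda}$.

Consider the squares of Lemma \ref{lem:cover} which meet $\pi$. Surround each of them by the circuit that $G_j$ provides for the metric $D(g+f)$. By \eqref{eq:J}, these circuits have total $D(g+f)$-length at most $\eps/2$, and their diameters sum to less than $\eta$. The maximal hulls of (G2) cover the squares and have diameter less than $\eta$.

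Now follow $\pi$. Whenever it enters a maximal hull, move along the cluster to the last point of $\pi$ in this hull, and continue from there. If $\pi$ starts in a hull, then $\bar B(x,\eta)$ meets the hull without being contained in it. It therefore meets the boundary of the hull, and we start from such a point instead. We treat the other endpoint in the same way.

The new path joins the two discs inside $B(x,1/4)$, and it uses each cluster at most once. On the remaining parts of $\pi$ we have $f\le2^JR+C$. Its $D(g+f)$-length is thus at most $e^{\xi(2^JR+C)-\Lambda}+\eps/2<\eps$. This contradicts $g+f\in\mathcal B$ and proves \eqref{eq:likely}.

\textbf{Step 3.} Take the lattice loop of Step 1 with $v=y-x$. Each of its oriented edges $(x',y')$ is the image of $(x,y)$ under a translation composed with a rotation by a multiple of $\pi/2$. By (P3) and \eqref{eq:likely}, with probability at least $1-N_3\eps-p/2\ge1-p$, the event $G_{j_1}$ holds and $L_{1/4}(x',y')<\eps$ for every edge.

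On $G_{j_1}$, each disc $\bar B(x',\eta)$ is surrounded by a circuit of length less than $\eps$ and diameter at most $8\cdot2^{-j_1/2}$. This circuit meets the paths attached to both adjacent edges. Concatenating, we obtain a closed path of length at most $2N_3\eps\le1/2$.

The part attached to an edge $(x',y')$ lies in $B(x',1/4)$, which is contained in $\{2<|z|<4\}$. So the closed path is homotopic to the lattice loop in this annulus. Hence $\Pro(Y_0>1/2)\le p$, which contradicts $u_0=0$.
\end{proof}

\section{Tightness across scales: proof of Theorem \ref{th:main}}

\subsection{Comparison with the LQG metric}
Let $L_{\min}(d)$ be the infimal $d$-length of a path in $B(0,10)$ of diameter at least $1/2$. By (G1), it is a.s.\ positive for $D_0$ and for $D_0^\LQG$.

\begin{Lemma}\label{lem:compare}
Let $(d_i)$ and $(d_i')$ be the families $(D_i)$ and $(D_i^\LQG)$, in either order. Let $j\ge6$ and $s\in\R$. Suppose that for each $i\in[j/2,j]$ there is $t_i$ with
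$$
\Pro(\log X(d_i;0,i)<t_i)\le p_0,\qquad\Pro(\log Y(d_i';0,i)>t_i+s)\le p_0.
$$
Then $L_{\min}(d_0')\le Ce^sX(d_0;0,0)$ with probability at least $1-C2^{-j}$. The constant $C$ does not depend on $D$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:good} and (P1), with the stated probability each $z\in\mathcal Z_j$ has an index $i(z)\in[j/2,j]$ such that
$$
Y(d_0';z,i(z))\le e^{s+\xi C_0}X(d_0;z,i(z)).
$$
Let $\pi\subset\bar B(0,2)$ be a path of finite $d_0$-length from $\partial B(0,1)$ to $\partial B(0,2)$. Set $\tau_0=0$. Given $\tau_l$, let $z_l\in\mathcal Z_j$ be the center of a square containing $\pi(\tau_l)$. Let $\tau_{l+1}$ be the next hitting time of $\partial B(z_l,2\cdot2^{-i(z_l)})$, if there is one. This stops at some $\tau_r$, and $\pi[0,\tau_r]$ has diameter at least $1-4\cdot2^{-j/2}\ge1/2$.

Each piece $\pi[\tau_l,\tau_{l+1}]$ has $d_0$-length at least $X(d_0;z_l,i(z_l))$. It is therefore surrounded by a circuit whose $d_0'$-length is at most $2e^{s+\xi C_0}$ times its own $d_0$-length.

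The maximal hulls of these circuits are disjoint and cover the connected set $\pi[0,\tau_r]$, so one of them contains it. Its cluster has diameter at least $1/2$ and total $d_0'$-length at most $2e^{s+\xi C_0}\len(\pi;d_0)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
For $\xi\le\xi_\crit$, $D^\LQG$ is a square-symmetric Weyl metric. Conversely, let $D$ be one. By \eqref{eq:coord}, the laws of $2^{\xi Qi}X(D_i^\LQG;0,i)$ and $2^{\xi Qi}Y(D_i^\LQG;0,i)$ do not depend on $i$.

\textbf{Step 1.} We show that $Q\ge2$. Lemma \ref{lem:compare} applies to $d=D^\LQG$ and $d'=D$, with
$$
s=C+\max_{j/2\le i\le j}\big(w_i+\xi(Q-2)i\log2\big).
$$
If $Q<2$, Corollary \ref{cor:w} gives $s\to-\infty$ as $j\to\infty$. Then $L_{\min}(D_0)=0$ a.s., which is impossible. Hence $\xi\le\xi_\crit$.

\textbf{Step 2.} We propagate lower bounds from a record to the coarser scales. Set $x_n:=a_n+\xi Qn\log2$. Apply Lemma \ref{lem:compare} with $d$ equal to $D$ rescaled at $n$, with $d'=D^\LQG$, and with
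$$
t_i=a_{n+i},\qquad s=C-\min_{j/2\le i\le j}(a_{n+i}+\xi Qi\log2).
$$
Since $L_{\min}(D_0^\LQG)>0$ a.s., there is $j_0$ such that
\begin{equation}\label{eq:rec}
x_n\ge\min_{j/2\le i\le j}x_{n+i}-C\quad\text{for all }n\in\Z,\ j\ge j_0.
\end{equation}
Fix $p\in(0,p_0]$, on which constants may now depend. We claim that if $n_*$ is a $0$-record, then
\begin{equation}\label{eq:back}
x_{n_*-l}\ge u_{n_*}+\xi Qn_*\log2-C\log(l+2)\quad\text{for all }l\ge0.
\end{equation}
For $l=0$, this is Proposition \ref{prop:conc} with $q=p_0$. For $1\le l\le j_0$, (G1) and (P1) bound $X_{n_*-l}$ below by the minimum of a bounded number of translates of $X_{n_*}$, multiplied by
$$
\exp\Big(-\xi\sup_{B(0,10\cdot2^{l-n_*})}|\phi_{n_*-l,n_*}|\Big).
$$
The law of this factor does not depend on $n_*$, so Proposition \ref{prop:conc} with a small $q$ gives \eqref{eq:back}. For $l>j_0$, \eqref{eq:rec} with $j=l$ gives $x_{n_*-l}\ge\min_{0\le l'\le l/2}x_{n_*-l'}-C$. We lose a constant each time $l$ is halved, and \eqref{eq:back} follows.

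\textbf{Step 3.} We show that every scale is an $M$-record, for some $M=M(p)$. Let $n\in\Z$. By Corollary \ref{cor:w}, the function $i\mapsto w_{n+i}-i^{1/5}$ attains its maximum over $i\ge0$, at some $m$. Since $(m+i)^{1/5}\le m^{1/5}+i^{1/5}$, the scale $n_*:=n+m$ is a $0$-record. By maximality, \eqref{eq:au} and \eqref{eq:back},
$$
w_{n_*}-m^{1/5}\ \ge\ w_n\ \ge\ w_{n_*}+\xi(Q-2)m\log2-C\log(m+2).
$$
As $Q\ge2$, this forces $m\le C$, and then $w_{n_*}\le w_n+C$. Using maximality again, $w_{n+i}\le w_n+C+i^{1/5}$ for all $i\ge0$.

\textbf{Step 4.} We verify axiom V. Proposition \ref{prop:conc} now applies at every $n\in\Z$. With $q=p_0$, it gives $\sup_n(u_n(p)-a_n)<\infty$ for each $p\le p_0$, so $(e^{-a_n}Y_n)_n$ is tight. With $q$ arbitrary, it shows together with \eqref{eq:au} that $(e^{a_n}/X_n)_n$ is tight.

Fix a round annulus $A$, and let $l$ be any integer which is large enough in terms of $A$. For $2^{-n-1}<r\le2^{-n}$, consider the $D_{n+l}$-distances across and around $rA$. By (G1), they are at least the minimum of a bounded number of translates of $X_{n+l}$. They are also at most the sum of a bounded number of translates of $Y_{n+l}$: cover a radial segment, or the middle circle, by discs of radius $2^{-n-l}$, and apply (G2) to the circuits around these discs.

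The oscillation and size of $\phi_{n,n+l}$ near $rA$ are tight by scaling. So the $D_n$-distances across and around $rA$, divided by $e^{a_{n+l}}$, are tight in $(0,\infty)$. Applying this to $X_n$ shows that $\sup_n|a_{n+l}-a_n|<\infty$ for every large $l$. We may thus divide by $\mathfrak c_r:=e^{a_n}$ instead.

Finally, let $h$ be the GFF coupled with $W$ as in Section 2.1. The continuous functions $h(r\cdot)-h_r(0)-\phi_{n,\infty}(r\cdot)$, $r>0$, form a tight family by scaling. Axiom V then follows from axiom III.

Axioms I--IV were obtained in Section 4, so $D$ is a weak LQG metric. Theorem \ref{th:known} concludes the proof.
\end{proof}

\section{Small noise regime: proof of Theorem \ref{th:counter}}

We first work on the torus $\T=\R^2/\Z^2$. The fields $\psi_j$, $j\ge0$, are defined by the same formula from a white noise on $\T\times(0,1]$. For $n\ge1$ and $K\ge1$, let $d$ be the metric with length element
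$$
e^{\xi\phi_{0,n}}\big(|dx_1|+K|dx_2|\big).
$$
Let $m_j(d):=\sup\{d(x,y):|x-y|_\infty\le2^{-j}\}$ and $\mu_j:=\|m_j(d)\|_{L^2}$, so that $m_0(d)$ is the diameter. The key point is that the following bound is uniform in the anisotropy $K$.

\begin{Prop}\label{prop:holder}
For $\xi\le1/200$ we have $\mu_j\le C2^{-j/2}\mu_0$ for all $j\ge0$, with $C$ independent of $n$, $K$ and $\xi$.
\end{Prop}

\begin{proof}
\textbf{Step 1.} Define $d_J$ like $d$, with $\phi_{J,n}$ in place of $\phi_{0,n}$, where $\phi_{J,n}=0$ for $J\ge n$. Set $\mu_j^J:=\|m_j(d_J)\|_{L^2}$. By the independence of scales, \eqref{eq:max} and Jensen's inequality,
\begin{equation}\label{eq:theta}
\Theta^{-1}\mu_j\le\mu_j^J\le\Theta\mu_j,\qquad\Theta:=C4^{\xi J}.
\end{equation}
The logarithm of a distance is a Lipschitz function of the field for the uniform norm. Where the distance is differentiable, its derivative in the direction $f$ is $\xi\int f\,d\ell$, where $\ell$ is the length measure of a geodesic. The covariance of $\psi_i$ is at most $1$, and it vanishes beyond distance $2^{-i}/5$. A geodesic spends length at most $m_i$ in a disc of that radius. The Gaussian Poincar\'e inequality therefore gives
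\begin{equation}\label{eq:var}
\Var d_J(x,y)\le\xi^2\mu_0^J\sum_{i\ge J}\mu_i^J,\qquad
\E\Var\big(d(x,y)\mid\psi_0,\dots,\psi_{J-1}\big)\le\xi^2\mu_0\sum_{i\ge J}\mu_i.
\end{equation}

\textbf{Step 2.} Fix $j\ge1$. The function $F(v):=\E d_J(0,v)$ is subadditive and invariant under both coordinate reflections. Let $\Delta:=\sup_{x,y}|d_J(x,y)-F(y-x)|$. The grid of mesh $4^{-j}$ has $256^j$ pairs of points, so \eqref{eq:var} gives
$$
\|\Delta\|_{L^2}\le16^j\Big(\mu_0^J\sum_{i\ge J}\mu_i^J\Big)^{1/2}+4\mu_{2j}^J.
$$
Let $0<t\le2^{-j}$. A $d_J$-geodesic from $0$ to $(1/2,0)$ contains $\lfloor1/t\rfloor$ consecutive pieces with horizontal displacement $\pm t/2$. One of them has length at most $2t\,m_0(d_J)$. So there is $s$ such that
$$
F(t/2,s)=F(t/2,-s)\le2t\,m_0(d_J)+\Delta.
$$
By subadditivity, $F(t,0)\le4t\,m_0(d_J)+2\Delta$. The same bound holds for $F(0,t)$. Hence
$$
m_j(d_J)\le8\cdot2^{-j}m_0(d_J)+5\Delta.
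$$

\textbf{Step 3.} Let $H:=\sup_j2^{j/2}\mu_j$, which is finite for fixed $n$ and $K$. Take $J=20j$. By Step 2 and \eqref{eq:theta},
$$
\mu_j\le C\Theta^2\Big(2^{-j}\mu_0+16^j\Big(\mu_0\sum_{i\ge20j}\mu_i\Big)^{1/2}+\mu_{2j}\Big)\le C2^{(80\xi-1)j}H.
$$
Thus $2^{j/2}\mu_j\le C2^{-j/10}H\le H/2$ for all $j$ larger than a constant. The supremum defining $H$ is therefore attained at a bounded index, and $H\le C\mu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
\textbf{Step 1.} We tune the anisotropy. Let
$$
\mathsf h:=\max_t\E d(0,(t,0)),\qquad\mathsf v:=\max_t\E d(0,(0,t)).
$$
By \eqref{eq:var} and Proposition \ref{prop:holder}, $\|d(x,y)\|_{L^2}\le\mathsf h+\mathsf v+C\xi\mu_0$. Choose a constant $j$ for which $\mu_j\le\mu_0/4$. Using the grid of mesh $2^{-j}$, we get
$$
\mu_0\le\mu_0/2+4^j(\mathsf h+\mathsf v+C\xi\mu_0).
$$
So there is $\xi_0>0$ such that $\mu_0\le C(\mathsf h+\mathsf v)$ for $\xi<\xi_0$.

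For fixed $n$, the ratio $\mathsf v/\mathsf h$ is continuous in $K$, equals $1$ at $K=1$, and tends to infinity with $K$. Given $\rho>1$, choose $K=K_n$ such that $\mathsf v=\rho\mathsf h$, and set $d^n:=d/\mathsf h$. Then, uniformly in $n$,
\begin{equation}\label{eq:mod}
\|m_j(d^n)\|_{L^2}\le C_\rho2^{-j/2}.
\end{equation}

\textbf{Step 2.} We extract an almost sure limit. Fix $x,y$ and $J$. For $n\ge J$, write
$$
\E\big(d^n(x,y)\mid\psi_0,\dots,\psi_{J-1}\big)=F_n(\phi_{0,J}).
$$
Here $\log F_n$ is $\xi$-Lipschitz on the separable space $C(\T)$, and $\sup_nF_n(0)<\infty$ by \eqref{eq:theta}. Along a subsequence $F_n$ converges pointwise, so $F_n(\phi_{0,J})$ converges in $L^2$ by dominated convergence.

Take a diagonal subsequence over $J$ and rational $x,y$. By \eqref{eq:var} and \eqref{eq:mod}, $d^n(x,y)$ is within $C_\rho2^{-J/4}$ of $F_n(\phi_{0,J})$ in $L^2$, so it is a Cauchy sequence. By \eqref{eq:mod} again, along a further deterministic subsequence $d^n$ converges uniformly a.s.\ to a continuous pseudo-metric $d^\infty$. This limit has $\mathsf h=1$ and $\mathsf v=\rho$.

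\textbf{Step 3.} We show that $d^\infty$ is a metric. Changing finitely many $\psi_j$ changes all the $d^n$ by a bounded factor. By Kolmogorov's zero--one law, the closed set $\{d^\infty=0\}$ is therefore a.s.\ deterministic. By stationarity, it has the form $\{(x,y):y-x\in\mathbb G\}$, where $\mathbb G$ is a closed subgroup of $\T$ which is invariant under the coordinate reflections.

Suppose that $\mathbb G$ contains some $v\ne0$. A Hausdorff limit of $d^n$-geodesics from $0$ to $v$ is then a nondegenerate continuum in $\mathbb G$. With $(a,b)$, the group $\mathbb G$ contains $(2a,0)$ and $(0,2b)$. So it contains an arc of a coordinate circle, hence the whole circle. This contradicts $\mathsf h,\mathsf v>0$.

Thus $d^\infty$ is a continuous metric on a compact space, and it induces the usual topology. It is a length metric, being a uniform limit of length metrics.

\textbf{Step 4.} We show that $d^\infty$ is a function of $\phi$. For each pair of frequencies $\pm\nu$, the Fourier coefficients $(\hat\psi_j(\pm\nu))_{j\ge0}$ split into a linear function of their sums $\hat\phi(\pm\nu)$ and an independent Gaussian residual $\zeta_\nu$. The field $\phi$ and the $\zeta_\nu$ are independent, and together they determine all the $\psi_j$.

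Resampling one $\zeta_\nu$ changes $\phi_{0,n}$ by a single Fourier mode, whose amplitude tends to $0$ as $n\to\infty$. It therefore leaves $d^\infty$ unchanged. Given $\phi$, the metric $d^\infty$ is thus a tail function of the $\zeta_\nu$. Hence $d^\infty=D^\T(\phi)$ a.s.\ for a Borel map $D^\T$. This map inherits covariance under translations and coordinate reflections from the $d^n$.

\textbf{Step 5.} We check Weyl scaling. Since $\hat k$ is analytic and nonzero, every Fourier coefficient of $\psi_0$ has positive variance. Adding a trigonometric polynomial $f$ to $\psi_0$ is therefore a Cameron--Martin shift, and it turns $d^n$ into $e^{\xi f}\cdot d^n$. So $e^{\xi f}\cdot d^n\to D^\T(\phi+f)$ a.s. Step 3 of the proof of Lemma \ref{lem:pathwise} identifies this limit as $e^{\xi f}\cdot D^\T(\phi)$.

By $(*)$, the identity extends to each smooth $f$. Lemma \ref{lem:pathwise} holds on $\T$ with the same proof, the cutoff $\chi$ being unnecessary. So the $D^\T$-lengths in an open set are a measurable function of the field in that set.

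\textbf{Step 6.} We pass to the plane. The covariance of $\phi$ has range at most $1/5$. On any open square of side $3/4$, the planar and toroidal fields therefore have the same law.

Cover the plane by countably many open squares of side $1/4$. In each of them, define lengths by applying the local function of Step 5 to the planar field. Two overlapping squares lie in a common square of side $3/4$, so these definitions a.s.\ agree on overlaps. They define a length metric $D^\rho(\phi)$, which coincides near each point with a copy of the toroidal metric. Hence $D^\rho(\phi)\in\mathcal M$.

Weyl scaling and covariance are statements about lengths in small squares, so $D^\rho$ inherits them. By Section 4, it has a version satisfying axioms I--IV.

Conversely, $D^\rho$ determines the lengths of $D^\T$, and hence the ratio $\mathsf v/\mathsf h=\rho$. Metrics with different $\rho$ are therefore not proportional. Finally, covariance under the rotation by $\pi/2$ would force $\rho=1$, so $D^\rho$ is not a multiple of $D^\LQG$.
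\end{proof}

\section{Appendix}

\subsection{Oscillations and maxima}
The variables $V_l:=2^{-l}\sup_{\bar B(z,4\cdot2^{-l})}|\nabla\psi_l|$ are i.i.d.\ with Gaussian tails, and
$$
O_i(z)\le8\sum_{0\le l<i}2^{l-i}V_l.
$$
Summing over $i$ and using Chernoff's bound, we find $C_1$ such that
\begin{equation}\label{eq:osc}
\Pro\Big(\sum_{i\le j}O_i(z)>C_1j\Big)\le8^{-j}.
\end{equation}
For $\beta\in\{1,2\}$ and $\lambda\ge0$, we have $\E\exp(\beta\psi_l(z)+8\lambda2^{l-i}V_l)\le2^{\beta^2/2}(1+C_\lambda2^{l-i})$. Taking the product over $l<i$ gives
\begin{equation}\label{eq:tilt}
\E\,e^{\beta\phi_{0,i}(z)+\lambda O_i(z)}\le C_\lambda2^{\beta^2i/2}.
\end{equation}
Take $\beta=\lambda=2$ and sum over a grid of mesh $2^{-i}$. For every bounded set $U$, and likewise on $\T$, we obtain
\begin{equation}\label{eq:max}
\E\,e^{2\sup_U|\phi_{0,i}|}\le C_U16^i,\qquad\Pro\big(\sup_US_i>s\big)\le C_Ue^{-2s}.
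\end{equation}

\begin{Lemma}\label{lem:thick}
With probability tending to one as $i\to\infty$, some dyadic square of level $i$ in $[0,1]^2$ has a center $z$ such that $S_i\ge-4\log i$ on $\bar B(z,4\cdot2^{-i})$.
\end{Lemma}

\begin{proof}
Madaule \cite{Mad} proved that $\sup_{[0,1]^2}S_i+\frac34\log i$ converges in law. So with probability tending to one, some square contains a point where $S_i\ge-\log i$. Its center satisfies $S_i(z)+O_i(z)\ge-\log i$. By \eqref{eq:tilt}, the probability that some center satisfies this and also $O_i(z)>3\log i$ is at most
$$
4^i\,\E\big[e^{2(S_i(z)+O_i(z)+\log i)}\,e^{O_i(z)-3\log i}\big]\le C/i.\qedhere
$$
\end{proof}

\subsection{Good scales}

\begin{Lemma}\label{lem:good}
If $p_0$ is small enough, there is $C_0$ with the following property. Let $E_i(z)$ be events of probability at least $1-2p_0$, each depending only on the restriction of $W$ to $\{0.8\le2^i|y-z|\le4.2\}$. Then with probability at least $1-C2^{-j}$, every $z\in\mathcal Z_j$ has at least $j/20$ indices $i\in[j/2,j]$ such that $E_i(z)$ holds and $O_i(z)\le C_0$.
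\end{Lemma}

\begin{proof}
Let $I$ be the set of multiples of $3$ in $[j/2,j]$, so that $|I|\ge j/7$ for large $j$. For fixed $z$, the events $(E_i(z))_{i\in I}$ are independent. The probability that at least a third of them fail is at most $2^{|I|}(2p_0)^{|I|/3}$, which is at most $8^{-j}$ for small $p_0$.

By \eqref{eq:osc}, except with probability $8^{-j}$, at most $j/40$ indices have $O_i(z)>C_0:=40C_1$. Since $2/21-1/40>1/20$ and $|\mathcal Z_j|\le C4^j$, a union bound concludes.
\end{proof}

The last lemma says that no point stays near the maximal height for a positive fraction of the scales.

\begin{Lemma}\label{lem:tube}
Fix $b>0$. With probability at least $1-Ce^{-cj^{1/5}}$, every $z\in\mathcal Z_j$ has fewer than $j/20$ indices $i\le j$ such that $O_i(z)\le C_0$ and $S_i(z)\ge-bj^{1/5}$.
\end{Lemma}

\begin{proof}
Let $v:=bj^{1/5}+C_0$. By \eqref{eq:max}, except with probability $Cje^{-2v}$, we have $S_i\le v$ on $B(0,11)$ for all $i\le j$. Suppose that this holds and that $z$ violates the conclusion. Let $\tau$ be the largest of its indices, and let $z'\in\mathcal Z_\tau$ be the center of the square of level $\tau$ containing $z$. Since $|z-z'|\le2^{-\tau}$, we have
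\begin{equation}\label{eq:tubeevent}
|S_\tau(z')|\le v\quad\text{and}\quad\#\{i\le\tau:|S_i(z')|\le v\}\ge j/20.
\end{equation}

Fix $\tau$ and $z'$. Under the probability measure with density $4^\tau e^{2S_\tau(z')}$, the sequence $(S_i(z'))_{i\le\tau}$ is a centered Gaussian random walk. From any starting point, the expected number of its visits to $[-v,v]$ in $j$ steps is at most $Cv\sqrt j$. By Markov's inequality and the strong Markov property, it makes $j/20$ visits with probability at most $2e^{-c\sqrt j/v}$.

Hence \eqref{eq:tubeevent} has probability at most $2\cdot4^{-\tau}e^{2v-c\sqrt j/v}$. Summing over $z'\in\mathcal Z_\tau$ and $\tau\le j$ gives at most $Cj\exp(Cj^{1/5}-cj^{3/10})$, which proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARV} R. Allez, R. Rhodes and V. Vargas, Lognormal $\star$-scale invariant random measures, \emph{Probab. Theory Related Fields} (2013).

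\bibitem{Bur} D. Burago, Periodic metrics, \emph{Adv. Soviet Math.} 9 (1992).

\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet, Tightness of Liouville first passage percolation for $\gamma\in(0,2)$, \emph{Publ. Math. IH\'ES} (2020).

\bibitem{DD} J. Ding and A. Dunlap, Liouville first-passage percolation: subsequential scaling limits at high temperature, \emph{Ann. Probab.} (2019).

\bibitem{DG1} J. Ding and E. Gwynne, Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity, \emph{Sci. China Math.} (2023), arXiv:2108.12060.

\bibitem{DG2} J. Ding and E. Gwynne, The critical Liouville quantum gravity metric induces the Euclidean topology, arXiv:2108.12067.

\bibitem{DG3} J. Ding and E. Gwynne, Uniqueness of the critical and supercritical Liouville quantum gravity metrics, \emph{Proc. Lond. Math. Soc.} (2023), arXiv:2110.00177.

\bibitem{DF} J. Dub\'edat and H. Falconet, Liouville metric of star-scale invariant fields: tails and Weyl scaling, \emph{Probab. Theory Related Fields} (2020), arXiv:1809.02607.

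\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer and X. Sun, Weak LQG metrics and Liouville first passage percolation, \emph{Probab. Theory Related Fields} (2020), arXiv:1905.00380.

\bibitem{FZ} M. Fang and O. Zeitouni, Consistent minimal displacement of branching random walks, \emph{Electron. Commun. Probab.} (2010).

\bibitem{GM1} E. Gwynne and J. Miller, Local metrics of the Gaussian free field, \emph{Ann. Inst. Fourier} (2020), arXiv:1905.00379.

\bibitem{GM2} E. Gwynne and J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$, \emph{Invent. Math.} (2021), arXiv:1905.00383.

\bibitem{Kah} J.-P. Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} (1985).

\bibitem{KT} L. K\"ohler-Schindler and V. Tassion, Crossing probabilities for planar percolation, \emph{Duke Math. J.} (2023), arXiv:2011.04618.

\bibitem{Mad} T. Madaule, Maximum of a log-correlated Gaussian field, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} (2015), arXiv:1307.1365.

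\bibitem{Pfe} J. Pfeffer, Weak Liouville quantum gravity metrics with matter central charge $\mathbf c\in(-\infty,25)$, \emph{Probab. Math. Phys.} (2024).

\bibitem{Sha} A. Shamov, On Gaussian multiplicative chaos, \emph{J. Funct. Anal.} (2016).

\end{thebibliography}

\end{document}
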